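\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newcommand{\RR}{{\mathbb R}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cP}{{\mathcal P}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{prop}[theorem]{Proposition}

\begin{document}
\title[3D Brinkman-Forchheimer-Navier-Stokes equations with white noise]
{Global well posedness and strong convergence\\ for the 3D Brinkman-Forchheimer-Navier-Stokes equations with space-time white noise}
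\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 60H17, 60H15; Secondary 76D06, 60H35.}
\keywords{Stochastic Navier-Stokes equations, Brinkman-Forchheimer, space-time white noise, renormalization, strong convergence, Morrey estimate}

\begin{abstract}
We prove that the 3D Navier-Stokes equations on the torus, with a Brinkman-Forchheimer term $a|u|^2u$ and driven by space-time white noise, are globally well posed after a mass renormalization whenever $4\nu a>1$. This is the condition already used for trace-class noise. The solutions with truncated noise converge globally in time, almost surely at an algebraic rate and in every $L^p(\Omega)$. The limit satisfies moment bounds which do not depend on the initial condition, and it is a Feller process with an invariant measure.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}

The motion of a viscous incompressible fluid through a porous medium is often modelled by adding a nonlinear drag, the Brinkman-Forchheimer term, to the Navier-Stokes equations. We study this model on the torus $\TT^3=(\RR/2\pi\mathbb Z)^3$, with a cubic drag:
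\begin{align}\label{eq}
\partial_tu-\nu\Delta u+(u\cdot\nabla)u+a|u|^2u+\nabla\pi&=\sigma\xi\quad\mbox{in }(0,\infty)\times\TT^3,\\
\dv u&=0\quad\mbox{in }(0,\infty)\times\TT^3.\nonumber
\end{align}
Here $u$ is the velocity, $\pi$ the pressure, $\nu>0$ the viscosity and $a>0$ the drag coefficient. The forcing $\xi$ is a space-time white noise with zero spatial mean, and $\sigma\in\RR$ is its strength.

Without noise, Hajduk and Robinson \cite{HR} proved global regularity for $4\nu a\geq1$. For trace-class noise, well posedness and invariant measures have been studied in many settings; see \cite{BM18,KM,KCM} and the references therein. Bessaih and Millet \cite{BM22} showed that the drag also removes the main obstacle in the numerical analysis of stochastic fluids: the implicit Euler scheme converges in $L^2(\Omega)$ with order almost $1/2$, without localization. In the cubic case their well posedness theorem assumes $4\nu a>1$. These results rest on energy estimates, and their constants depend on the trace of the covariance. They give no information when all Fourier modes are forced equally.

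With white noise, the velocity is a distribution of regularity just below $-1/2$, and neither nonlinear term in \eqref{eq} is classically defined. For the Navier-Stokes equations ($a=0$) in 2D, global solutions were obtained by Da Prato and Debussche \cite{DPD}, and by Hairer and Rosati \cite{HaRo} without using an invariant measure. In 3D, Zhu and Zhu \cite{ZZ} constructed local solutions by the methods of \cite{Hai,GIP}. Hofmanov\'a, Zhu and Zhu \cite{HZZ} constructed global solutions by convex integration; these are not unique. Yamazaki \cite{Yam} obtained a global theory with $-\Delta$ replaced by $(-\Delta)^{5/4}$, which makes the solution more regular.

Without convection and pressure, \eqref{eq} is a vector version of the dynamical $\Phi^4_3$ model. Global bounds for that model use $L^p$ estimates with large $p$ \cite{MW} or the maximum principle \cite{GH,MoW}. The pressure obstructs both. Chevyrev and Gubinelli \cite{CG} reduced a priori estimates for a large class of singular equations to a local bound for the deterministic equation, independent of boundary values. No such bound holds here: for every function $b(t)$, the pair $u=b$, $\pi=-x\cdot(b'+a|b|^2b)$ is a local solution without noise.
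\medskip

In this paper we prove that \eqref{eq}, with a linear counterterm, is globally well posed for $4\nu a>1$ and any $\sigma$. We also prove the strong convergence of the solutions with truncated noise, moment bounds uniform in the initial condition, and the existence of an invariant measure (Theorem \ref{main}). To our knowledge, this is the first global well posedness result for a 3D incompressible fluid model with the usual Laplacian and space-time white noise.

The main new ingredient is a Morrey estimate for the deterministic equation (Proposition \ref{morrey}). A solution coarse-grained at frequency $k$ is driven by forces which correspond to a velocity of size $k^{1/2}$, and we must show that it stays much smaller than $k$. A local $H^1$ estimate loses a factor $r^{-1/2}$ on balls of radius $r$. At $r=1/k$ this is exactly borderline. We gain a small power of $r$ by testing the vorticity equation against a singular weight, which eliminates the pressure, and then using Hardy's inequality.

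Several ideas come from earlier work. The effective force and its remainder are those of Kupiainen \cite{Kup} and Duch \cite{Duch}. Deriving a priori bounds from a coarse-grained equation goes back to \cite{MoW,DGR}; see also \cite{CG}. The Feynman integrals are bounded by a H\"older inequality for graphs, as in \cite{AB}. The iteration over radii is Campanato's, and the small gain is in the spirit of Meyers' estimate; see \cite{Gia}.
\smallskip

Section \ref{s2} introduces the kernels and local norms. Section \ref{s3} describes the noise and states the main theorem. In Section \ref{s4} we define the counterterm and estimate the effective force. Section \ref{s5} contains the a priori estimates, and Section \ref{s6} the proof of convergence. The Morrey estimate is proved in the Appendix.

Unless stated otherwise, $C$ denotes a deterministic constant, which may vary from line to line and depends neither on the scales $k,N$ nor on the initial condition. We write $x\lesssim y$ for $x\leq Cy$.

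\section{Notations and preliminary results}\label{s2}

Replacing $u(t)$ by $\nu^{-1}u(t/\nu)$, we assume in all proofs that
\[\nu=1,\qquad a>\tfrac14 .\]
Functions on $\TT^3$ are identified with periodic functions, and $*$ is the convolution on $\RR\times\RR^3$. Let $\Pi$ be the Leray projection, which preserves constants, and set
\[\cL=\partial_t-\Delta,\qquad\cN(v)=\dv(v\otimes v)+a|v|^2v .\]
Let $\cC^s$ be the closure of the smooth divergence free fields in the Besov space $B^s_{\infty,\infty}(\TT^3)$.

We call a function of $(t,x)$ \emph{smooth} if it is locally bounded in time with values in every $C^j(\TT^3)$. If $X$ and $f$ are smooth, $\dv X=0$ and $\lambda\in\RR$, the equation
\begin{equation}\label{classical}
\cL v+\lambda v+\Pi\cN(v+X)=\Pi f
\end{equation}
has a unique global smooth solution for every smooth divergence free initial condition. This is the classical $H^1$ estimate of \cite{HR,BM22}. Testing with $-\Delta v$ and using $a>1/4$ gives a positive multiple of $\|\Delta v\|_{L^2}^2+\||v|\nabla v\|_{L^2}^2$. The terms containing $X$ or $f$ are bounded by a small fraction of this quantity plus a constant times $1+\|v\|_{H^1}^2$. Since $H^1$ is subcritical, smoothness persists.

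\subsection{A decomposition of the Stokes kernel}
The scales $k,j,\ell,L,N$ are always powers of $2$. For $z=(t,x)$ set
\[\|z\|=(t^2+|x|^4)^{1/4},\qquad z/k=(k^{-2}t,k^{-1}x),\qquad Q_r=[-r^2,0]\times\overline{B_r}.\]
Let $\chi$ be a $C^\infty$ non increasing function on $[0,\infty)$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. We extend $\chi$ and $\chi'$ by $0$ to $t<0$.

Let $p_t$ be the heat kernel of $\RR^3$, and let $H(t,\cdot)=1_{\{t\geq0\}}e^{t\Delta}(4\pi|x|)^{-1}$. This function is homogeneous of degree $-1$, is $C^\infty$ on $\{t\geq0\}\setminus\{0\}$, and satisfies $-\Delta\cL H=\delta_0$. Define
\[G_{>k}=(\nabla\dv-\Delta)\big(\chi(k\|\cdot\|)H\big),\qquad G_k=G_{>k/2}-G_{>k}.\]
The matrix kernel $G_{>k}$ is even in $x$ and supported in $\{t\geq0,\ \|z\|\leq1/k\}$. It satisfies $|\nabla^iG_{>k}|\lesssim\|z\|^{-3-i}$, so that $G_{>k}$ and $\nabla G_{>k}$ have $L^1$ norms $O(k^{-2})$ and $O(k^{-1})$. Since $\nabla\dv-\Delta=-\Delta\Pi$, the field $G_{>k}*F$ is divergence free and
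\begin{equation}\label{GJ}
\cL(G_{>k}*F)=\Pi(F-J_k*F),\qquad J_k:=\delta_0+\Delta\cL\big(\chi(k\|\cdot\|)H\big).
\end{equation}
The kernel $J_1$ is a finite measure in $t\in[0,1]$ with values in $C_c^\infty(\RR^3)$, and $J_k=k^5J_1(k^2t,kx)$.

A kernel $\cK(t,x)$ is called \emph{regular} if it vanishes for $t\notin[0,C]$ and has bounded variation in $t\in\RR$ with values in the Schwartz space. We then write $\cK_k=k^3\cK(k^2t,kx)$. The kernels $G_k$ are of this form.

\subsection{Local norms}
Let $\rho$ be a large constant, fixed in Section \ref{s4}. For a velocity field $\phi$ and a force $F$, set
\begin{align*}
[\phi]_k(z)&=k^{-1}\sum_{i\leq2}\big\|\nabla^i\big(\phi(z+\cdot/k)\big)\big\|_{C_t^{3/5}L_x^\infty(Q_\rho)},\\
[F]^*_k(z)&=k^{-3}\sup|t-s|^{-3/5}\Big|\int_{[s,t]\times B_1}F(z+z'/k)\cdot\psi(x')\,dz'\Big| .
\end{align*}
The supremum is over $-1\leq s<t\leq0$ and $\psi\in C_c^3(B_1)$ with $\|\psi\|_{C^3}\leq1$. Both quantities depend only on the past of $z$.

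For non negative functions, we write $e\preceq e'$ if $e\leq\varpi*e'$ for a positive measure $\varpi$ on $[0,Ck^{-2}]\times\TT^3$ of mass at most $C$. Each local estimate below looks back in time by at most a fixed multiple of $k^{-2}$. We choose $\Lambda$ larger than ten times the sum of these finitely many multiples, and set
\[t_k=\Lambda k^{-2}.\]
A bound ``on an interval $I$'' means a bound on $I\times\TT^3$.

\begin{lemma}\label{local}
(i) We have $[\phi]_k\leq\frac12[\phi]_{k/2}$, $[\phi]_{k/2}\preceq[\phi]_k$ and $[F]_k^*\lesssim[F]^*_{k/2}$. Moreover $[F]^*_{k/2}(z)\leq C_0\sup_{z+Q_{3/k}}[F]_k^*$ for an absolute constant $C_0\geq1$.

(ii) If $\cK$ is regular, then $[\cK_k*F]_k\preceq[F]_k^*$ and $[\Pi\cK_k*F]_k\preceq\log k\,[F]_k^*$. For $s\in(0,1]$,
\[\|G_k*F(t)\|_{\cC^{-s}}\lesssim k^{1-s}\sup_{[t-t_k,t]}[F]_k^* .\]

(iii) Suppose that $\cL\phi=\Pi J_k*F$ for $t>0$. Then for $t\geq t_k$,
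\begin{equation}\label{theta}
\phi=\Theta_k*\phi+\Pi\cK_k*F,
\end{equation}
where $\cK$ is regular and $\Theta_k$ is a probability density supported in $\{\frac12\leq k^2t\leq1\}$. If $\mathrm{Av}_k|\phi|(z)$ denotes the mean of $|\phi|$ over $z+Q_{1/k}$, then
\begin{equation}\label{reg}
[\phi]_k\preceq k^{-1}\mathrm{Av}_k|\phi|+\log k\,[F]_k^* .
\end{equation}
\end{lemma}
\begin{proof}
Part (i) follows by scaling and covering.

For (ii), write $\cK_k*F=(\partial_t\cK_k)*\mathcal I$, where $\mathcal I$ is a time primitive of $F$. The measure $\partial_t\cK$ is finite and has zero integral in time, so only increments of $\mathcal I$ appear. A partition of unity in $x$ gives the first bound. For the second one, note that $(1-\Delta)\cK$ is regular and that the kernel of $\Pi(1-k^{-2}\Delta)^{-1}$ has norm $O(\log k)$ in $L^1(\TT^3)$. Indeed, its Littlewood-Paley piece at frequency $\ell$ has norm $O(\min(1,k^2/\ell^2))$. The last bound holds because $G_k$ is a sum of second space derivatives of kernels $k^{-2}\cK_k$ with $\cK$ regular.

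For (iii), use $\cL(\chi(t)p_t)=\delta_0-\Theta_1$ with $\Theta_1=-\chi'(t)p_t$, and take $\cK=(\chi p)*J_1$. Since $\Theta_1$ is a Schwartz function, \eqref{reg} follows from \eqref{theta} and (ii).
\end{proof}

\section{Global well posedness and moment estimates}\label{s3}

\subsection{The driving noise and the renormalized equation}
Let $W$ be a two-sided cylindrical Wiener process on the space of divergence free $L^2$ fields with zero mean, so that $\Pi\xi=\partial_tW$. Let $\theta\in C_c^\infty(\RR^3)$ be radial and equal to $1$ near $0$, and let $P_N$ be the Fourier multiplier with symbol $\theta(\cdot/N)$. For $N\geq2$ and a constant $c_N$, consider
\begin{equation}\label{uN}
du_N+\big[-\nu\Delta u_N+\Pi\cN(u_N)\big]dt=c_Nu_N\,dt+\sigma P_N\,dW,\qquad u_N(0)=P_Nu_0 .
\end{equation}
The noise in \eqref{uN} has finite rank.

Let $X(t)=\sigma\int_{-\infty}^te^{(t-s)\Delta}dW(s)$ and $X_N=P_NX$. It is classical that the norm of $X$ in $C([0,T];\cC^{-1/2-\kappa})$ has moments of all orders for every $\kappa>0$. By symmetry, $\EE(X_N\otimes X_N)=s_N\mathrm{Id}$ for a constant $s_N$. Write
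\begin{equation}\label{cN}
c_N=5as_N+c_N',
\end{equation}
where $c_N'$ is defined in \eqref{cprime} below. Then $v=u_N-X_N$ solves $\cL v=\Pi F[v]$, where, with $U=X_N+v$,
\begin{equation}\label{F}
F[v]=-\dv\big(U\otimes U-s_N\mathrm{Id}\big)-a\big(|U|^2-5s_N\big)U+c_N'U .
\end{equation}
The first two terms are Wick ordered in $X_N$. By \eqref{classical}, $v$ is global and smooth.

The covariance $\Gamma_{N,N'}(z)=\EE\big(X_N(z)\otimes X_{N'}(0)\big)$ is even in $x$. By Poisson summation, its Littlewood-Paley piece at frequency $\ell$ is $O(\ell(1+\ell\|z\|)^{-10})$ for $|x|\leq\pi$. Each space derivative costs a factor $\ell$, and a time derivative costs $\ell^2$. Hence, for $\|z\|\leq1$,
\begin{equation}\label{cov}
|\Gamma|+\|z\|\,|\nabla\Gamma|+\|z\|^2|\partial_t\Gamma|\lesssim\|z\|^{-1}.
\end{equation}
The difference of two such covariances, all of whose cutoffs are at least $N$, satisfies \eqref{cov} with the extra factor $\min(1,(N\|z\|)^{-1})$.

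\subsection{The main theorem}

\begin{theorem}\label{main}
Let $4\nu a>1$ and $\sigma\in\RR$, and let $c_N$ be given by \eqref{cN}. There exists $\kappa_0>0$ such that the following holds for all $\kappa\in(0,\kappa_0)$, with $\cE=\cC^{-1/2-\kappa}$.

(i) For every $u_0\in\cE$ there is an adapted process $u\in C((0,\infty);\cE)$ such that $u(t)\to u_0$ in distributions as $t\to0$, and such that for some $\gamma>0$, all $0<\tau<T$ and all $p,q\geq1$,
\begin{gather}
\sup_NN^\gamma\sup_{t\in[\tau,T]}\|u_N(t)-u(t)\|_\cE<\infty\quad\mbox{a.s.},\label{as}\\
\EE\Big(\sup_{t\in[\tau,T]}\|u_N(t)-u(t)\|_\cE^p\Big)\leq C(p,q,\kappa,\tau,T,\|u_0\|_\cE)\,(\log N)^{-q}.\label{strong}
\end{gather}

(ii) The limit does not depend on $\theta$, nor on the smooth approximation of $u_0$ in $\cE$. Almost surely, the map $u_0\mapsto u$ is locally H\"older continuous from $\cE$ to $C([\tau,T];\cE)$.

(iii) For all $p\geq1$ and $t>0$,
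\begin{equation}\label{cdi}
\EE\Big(\sup_{u_0\in\cE}\|u(t)\|_\cE^p\Big)\leq C(p,\kappa)\,(1+t^{-2p}).
\end{equation}
The same bound holds for $u_N$, uniformly in $N$.

(iv) The solutions form a Feller Markov process on $\cE$, which has an invariant probability measure with moments of all orders.
\end{theorem}

\begin{remark}
As usual for singular equations, the solution of \eqref{eq} is defined as the limit of \eqref{uN}, and uniqueness is understood in the sense of (ii). We do not claim that the rate in \eqref{strong} or the power of $t$ in \eqref{cdi} is optimal. Time discretizations, the uniqueness of the invariant measure and the case $4\nu a\leq1$ are not treated.
\end{remark}

\section{Moment estimates of the effective force}\label{s4}

Let $\beta\in(0,\frac14)$ be the exponent in Proposition \ref{morrey}; it depends only on $a$. We fix, in this order,
\[\epsilon=\frac\beta{10},\quad\kappa_0=\frac\epsilon2,\quad A\geq3\mbox{ with }2^{A-1}\geq2C_0,\quad\mbox{an integer }\bar n\geq\frac A\epsilon,\quad\rho=4\bar n,\]
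and then $\Lambda$. All scales $k$ are at least $k_0$, a deterministic constant chosen last and large enough to absorb the other constants. Set
\[\mu_k=k^{-1/2+\epsilon}\leq k^{-\epsilon}.\]

\subsection{Trees and the counterterm}
Give the three terms of \eqref{F} the weights $1$, $2$ and $4$. The equation $\mathbb F=F[\phi+G_{>k}*\mathbb F]$ has a unique solution as a formal series graded by weight. Its terms are indexed by planar rooted trees. A vertex is \emph{quadratic}, \emph{cubic} or a \emph{mass vertex}, and has respectively $2$, $3$ or $1$ ordered slots. Each slot holds a leaf $\phi$, a leaf $X_N$, or a child attached through $G_{>k}$. The divergence at a quadratic child is moved onto this kernel. The leaves $X_N$ at one vertex are Wick ordered.

Let $m$ be the number of leaves $\phi$. Let $n$ be the number of leaves $X_N$ plus four times the number of mass vertices. The weight of the tree is $m+n-1$. Let $F_k^{m,n}=F_{k,N}^{m,n}$ be the $m$-linear sum of all trees with given $m$ and $n$. The \emph{effective force} is
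\[F_k[\phi]=\sum_{2\leq m+n\leq\bar n+1}F_k^{m,n}(\phi,\dots,\phi).\]
For $m+n=2$ we have $F_k^{m,n}=\dv S^{m,n}$, where $S^{m,n}$ is the corresponding part of the quadratic tensor in \eqref{F}.

Expectations are computed by Wick's formula, pairing leaves $X_N$ which belong to different vertices. This produces graphs whose edges are tree edges and pairs. The \emph{degree} of an edge is $3$ for $G_{>k}$, $4$ for $\nabla G_{>k}$ and $1$ for a pair. Two kinds of subgraphs, called \emph{blocks}, need special care.
\begin{itemize}
\item A \emph{loop} consists of a vertex and one of its quadratic children, joined by exactly one pair. Its kernel $\nabla G_{>k}\,\Gamma$ has degree $5$ and is odd in $x$.
\item A \emph{mass block} is a subtree of weight $4$ with a cubic root, containing two pairs. Exactly one of its slots is not used by its internal edges.
\end{itemize}
A mass block consists either of two cubic vertices joined by three edges, or of a cubic vertex and two quadratic ones. In the second case, the numbers of slots available for pairs are $(1,2,2)$ if both quadratic vertices are children of the root, and $(2,1,2)$ if the three vertices form a chain. The two vertices not joined by a tree edge must therefore be paired. So the block is a triangle, whose sides have degrees $(4,4,2)$ or $(5,4,1)$, and a side of degree $5$ is a loop. In particular no block has a bridge.

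For a block $B$, let $W_B(\eta)$ be the product of its internal kernels and coupling constants, as a function of the positions $\eta$ of its other vertices relative to its root. Let $W_B^\circ$ be the same product computed with $G_{>4}$. Define
\begin{equation}\label{cprime}
c_N'\,\mathrm{Id}=-\sum_B\int W_B^\circ(\eta)\,d\eta,
\end{equation}
where the sum is over the finitely many planar shapes of mass blocks. The right hand side commutes with signed permutations of the coordinates, so it is indeed a multiple of the identity.

\subsection{The main stochastic estimate}

\begin{prop}\label{stoch}
There exists $\delta>0$ with the following property. For each bounded interval $I$ there is a random scale $K_I\geq k_0$, whose moments are finite and bounded in terms of $|I|$, such that on $I$, for all $k\geq K_I$, $N\leq N'$, $2\leq m+n\leq\bar n+1$ and all fields $\phi_i$,
\begin{align}
\big[F^{m,n}_{k,N}(\phi_1,\dots,\phi_m)\big]_k^*&\leq C\mu_k^n\prod_i[\phi_i]_k,\label{tree}\\
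\big[(F^{m,n}_{k,N}-F^{m,n}_{k,N'})(\phi_1,\dots,\phi_m)\big]_k^*&\leq N^{-\delta}\mu_k^n\prod_i[\phi_i]_k.\label{treediff}
\end{align}
For $m+n=2$ the same bounds hold for $kS^{m,n}$. The bound \eqref{treediff} also holds when $N=N'$ and the two forces are built from two given cutoff functions $\theta$.
\end{prop}
\begin{proof}
For $n=0$ the trees are deterministic, and \eqref{tree} follows from the integrability of $G_{>1}$ and $\nabla G_{>1}$. Let $n\geq1$.

\noindent{\bf Step 1: Reduction to a second moment.}
Rescale space-time by $z\mapsto z/k$, velocities by $k$ and forces by $k^3$. Then $F_k^{m,n}$ becomes $k^{-n/2}\tilde F_N$, where $\tilde F_N$ is the same sum of trees with the kernel $G=G_{>1}$ and the field $k^{-1/2}X_N(\cdot/k)$. The covariance of this field satisfies \eqref{cov} on $\{\|z\|\leq k\}$, with $N/k$ in place of $N$ for differences.

Let $e_1,\dots,e_m$ be plane waves with frequencies $p_i\in\RR^4$. For $[s,t]\times\mathrm{supp}\,\psi$ in a fixed bounded set, put
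\[Y_N=\int_s^t\!\!\int\tilde F_N(e_1,\dots,e_m)\cdot\psi .\]
We shall prove that for all small $\delta'>0$,
\begin{equation}\label{second}
\|Y_N\|_{L^2(\Omega)}+\Big(\frac Nk\Big)^{\delta'}\|Y_N-Y_{N'}\|_{L^2(\Omega)}\lesssim(\log k)^C|t-s|^{2/3}\|\psi\|_{C^1}\prod_i\langle p_i\rangle^{1/40}.
\end{equation}
If the root is quadratic, its divergence is moved onto $\psi$, so the proof also covers $S^{m,n}$.

Let us deduce the proposition. By Gaussian hypercontractivity, \eqref{second} holds in every $L^q(\Omega)$. Kolmogorov's criterion then bounds the $3/5$-H\"older seminorm in $(s,t)$. In rescaled variables, the output on $z+Q_1$ depends only on the inputs on $z+Q_{\rho/2}$. Extend each input from this set to a periodic function on a larger fixed box, using a reflection in time and a cutoff. The extension is bounded in $H_t^{0.58}H_x^2$ by $C[\phi_i]_k(z)$. The Cauchy-Schwarz inequality gives
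\[\sum_p\langle p\rangle^{1/20}|\hat\phi_i(p)|\lesssim[\phi_i]_k(z),\qquad\sum_p\langle p\rangle^{21/20}|\hat\psi(p)|\lesssim\|\psi\|_{C^3}.\]
It therefore suffices to control a weighted supremum over plane waves and over the $O(k^5)$ boxes covering $I\times\TT^3$. We bound this supremum by an $\ell^q$ norm with $q$ large. If $\delta'\leq\epsilon/4$, the best constants in \eqref{tree} and \eqref{treediff} thus have $L^q(\Omega)$ norms $O(k^{-n/2+\epsilon/2})$ and $O(k^{-n/2+\epsilon/2}N^{-\delta'})$. Since $\mu_k^n\geq k^{-n/2+\epsilon}$, Markov's inequality, summed over $k$ and over the pairs $(N,2N)$, gives $K_I$ with $\delta=\delta'/2$.

\noindent{\bf Step 2: Combinatorics.}
By Wick's formula, $\EE|Y_N|^2$ is a finite sum of graphs built on two trees. Suppose that some vertex and all its descendants carry no input and have all their leaves paired among themselves. Call this a \emph{vacuum subtree}. Its weight is odd, so it has an odd number of quadratic vertices. Its value is a vector which does not depend on $x$ and changes sign under $x\mapsto-x$. Hence it vanishes, and we discard such graphs.

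Distinct loops are disjoint. Indeed, the child in a loop has only one other slot, whereas being the parent in a loop requires two, and no vertex has the four slots needed to be the parent in two loops.

A mass block $B$ either contains or is disjoint from any other block $B'$. Indeed, $B$ is joined to the rest of the graph by at most two edges, one of which leads to the parent of its root. If $B'$ met $B$ without being contained in it, then $B'$, having no bridge, would use both edges. The cubic root of $B$ would then be a non root vertex of $B'$. So $B'$ would consist of two cubic vertices, and three of its edges would leave $B$, which is impossible.

Now expand each mass vertex according to \eqref{cprime}. Since the mass blocks are disjoint and the slots are ordered, graphs with expanded mass vertices correspond bijectively to graphs without mass vertices together with a subset of their mass blocks. Summing over the subsets replaces the kernel of each mass block by
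\[\widehat W_B=W_B-\delta_0\int W_B^\circ .\]
For a loop not contained in a mass block, set $\widehat W_B=W_B$. Having no bridge, a block lies inside or outside any vacuum subtree, so discarding these is compatible with the regrouping.

Contract every maximal block to its root, and call the result the \emph{reduced graph}. The value of the graph is
\begin{equation}\label{pairing}
\Big\langle\bigotimes_B\widehat W_B,\Psi\Big\rangle .
\end{equation}
Here $\Psi(\eta)$ is the integral, over the vertices of the reduced graph, of all the remaining factors. The variables $\eta=(\eta_B)$ enter $\Psi$ only by translating edges and inputs.

\noindent{\bf Step 3: The blocks.}
We claim that for every $\alpha\in(0,1)$ and every function $\Psi$ of $\eta_B$ which is H\"older continuous for the parabolic distance,
\begin{equation}\label{block}
|\langle\widehat W_B,\Psi\rangle|\lesssim\log k\,\|\Psi\|_{C^\alpha},
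\end{equation}
and that the difference between two cutoffs at least $N$ gains a factor $(k/N)^{\alpha/2}$.

Cut each side of $B$ into dyadic slices, using a partition of unity in $\|z\|$. Let $1/\ell$ and $1/L$ be the lengths of the longest and shortest sides, so that $L\geq\ell$. We show that a slice $W_{\ell,L}$ satisfies
\begin{equation}\label{slice}
\Big|\int W_{\ell,L}\Psi\Big|\lesssim\frac\ell L\sup_{\|\eta\|\lesssim1/\ell}|\Psi|+L^{-\alpha}|\Psi|_\alpha,
\end{equation}
where $|\cdot|_\alpha$ is the H\"older seminorm. For a block with two vertices, $L=\ell$ and the slice has $L^1$ norm $O(1)$. In a triangle, the two longest sides are comparable and the total degree is $10$. If the shortest side has degree $b$, the $L^1$ norm of the slice is $O((\ell/L)^{5-b})$. This gives \eqref{slice} for $b\leq4$. If $b=5$, the shortest side is odd in its space variable. We may then subtract from the other factors their value when this space variable is zero. This gains $\ell/L$ on the two long sides and $L^{-\alpha}$ on $\Psi$, which proves \eqref{slice}.

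When $\ell$ exceeds a fixed constant, the slices of $W_B$ and $W_B^\circ$ coincide for a mass block, and the slices have zero integral for a loop. So we may replace $\Psi$ by $\Psi-\Psi(0)$, and the sum of these slices is at most
\[C\sum_{1\leq\ell\leq L}\big(\ell^{1-\alpha}L^{-1}+L^{-\alpha}\big)|\Psi|_\alpha\lesssim|\Psi|_\alpha .\]
The other slices of $W_B$ have $\ell\sim1$. The other slices of $W_B^\circ$ have $1/k\lesssim\ell\lesssim1$ in rescaled variables. They are tested against a constant and contribute $O(\log k)$. This proves \eqref{block}. A difference of covariances brings a factor $\min(1,Lk/N)\leq(Lk/N)^{\alpha/2}$, and the same sums converge.

By interpolation, a functional bounded on $C^{\alpha'}$, applied in one group of variables, maps $C^\alpha$ into $C^{\alpha-\alpha'}$ in the other variables when $\alpha'<\alpha$. Hence \eqref{pairing} is at most $C(\log k)^C\|\Psi\|_{C^\alpha}$ for any fixed $\alpha>0$.

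\noindent{\bf Step 4: Power counting.}
Let $U$ be a set of vertices of the unreduced graph, of total weight $\mathsf w$. Suppose that the tree edges split $U$ into $\mathsf r$ components, $\mathsf q$ of which have a quadratic root. Let $\mathsf e$ be the number of slots of $U$ not used by edges inside $U$. Counting slots shows that $U$ contains $(\mathsf w+\mathsf r-\mathsf e)/2$ pairs. So the degrees of the edges inside $U$ add up to $5(|U|-1)+\mathfrak d(U)$, where
\[\mathfrak d(U)=5-\tfrac12(5\mathsf r+\mathsf e+\mathsf w+2\mathsf q)\in\mathbb Z .\]
Each component contributes at least $2$ to $\mathsf w+2\mathsf q$. Hence $\mathfrak d(U)\leq-2$ if $\mathsf r\geq2$.

Suppose that $\mathsf r=1$, $|U|\geq2$ and $\mathfrak d(U)\geq0$. Vacuum subtrees being excluded, we have $\mathsf e\geq1$, and so $\mathsf w+2\mathsf q\leq4$. Since $\mathsf e+\mathsf w$ is odd, $(\mathsf q,\mathsf w,\mathsf e)$ is one of $(1,2,1)$, $(0,3,2)$ and $(0,4,1)$. These are exactly the blocks, and they have $\mathfrak d=0$.

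It follows that in the reduced graph, the edges inside any set $U'$ of at least two vertices have total degree at most $5(|U'|-1)-1$. The total is at most $5(|U'|-1)-2$ if $U'$ contains both roots.

Add a vertex fixed at the origin, joined to each root by an edge carrying the test function $1_{[s,t]}\psi$, or $1_{[s,t]}\nabla\psi$. Give these two edges the exponent $\vartheta_e=2/3$. Give every other edge, of degree $b_e$, the exponent $\vartheta_e=b_e/5+\varsigma$. Since $4/3-2/5<1$, for $\varsigma>0$ small enough we have
\[\sum_{e\subset U'}\vartheta_e\leq|U'|-1\quad\mbox{for every non empty vertex set }U'.\]
By Edmonds' theorem \cite{Edm}, a non negative vector satisfying these inequalities is a convex combination $\sum_{\mathsf f}\lambda_{\mathsf f}1_{\mathsf f}$ of indicator vectors of forests. For any functions $L_e$ on the edges, we can thus write
\[\prod_e|L_e|=\prod_{\mathsf f}\Big(\prod_{e\in\mathsf f}|L_e|^{1/\vartheta_e}\Big)^{\lambda_{\mathsf f}}.\]
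All vertices stay in a bounded set. H\"older's inequality, followed by integration along each forest, gives
\begin{equation}\label{holder}
\int\prod_e|L_e|\lesssim\prod_e\|L_e\|_{L^{1/\vartheta_e}},
\end{equation}
where the norms are taken over a bounded set.

The test functions have norm $O(|t-s|^{2/3}\|\psi\|_{C^1})$ and are never translated. The slice at scale $\ell$ of $G$, $\nabla G$ or $\Gamma$ has norm $O(\ell^{-5\varsigma})$. Apart from the jump of $G$ at $t=0$, it is Lipschitz at that scale. So for small $\alpha>0$,
\[\|L_e\|_{L^{1/\vartheta_e}}\lesssim1,\qquad\|L_e(\cdot+y)-L_e\|_{L^{1/\vartheta_e}}\lesssim\|y\|^\alpha .\]
For a difference of covariances, both bounds gain a factor $(k/N)^\alpha$. The inputs are bounded, with $C^\alpha$ norms $O(\langle p_i\rangle^\alpha)$. Applying \eqref{holder} to $\Psi$ and to its increments, we get
\[\|\Psi\|_{C^\alpha}\lesssim|t-s|^{4/3}\|\psi\|_{C^1}^2\prod_i\langle p_i\rangle^{1/20}.\]
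With Step 3, this bounds the first term in \eqref{second}.

Finally, expand $\EE|Y_N-Y_{N'}|^2$ into four terms, whose signs add up to zero. They are sums over the same graphs and differ only by the covariances. Each block lies in one tree, and so carries the counterterm of its own cutoff. Changing the blocks and the other pairs one at a time gains a positive power of $k/N$. This proves \eqref{second}. The argument is the same for two cutoff functions.
\end{proof}

\section{A priori estimates}\label{s5}

We first state the deterministic estimate, which is proved in the Appendix. Given $\lambda\geq1$, $r_0\in(0,1]$ and $\tau_1<\tau_2$, set for $e\geq0$
\[\langle e\rangle=\sup_{x\in\TT^3}\ \sup_{r_0\leq r\leq1}r^{-2-\beta}\int_{\tau_1}^{\tau_2}e^{-\lambda(\tau_2-t)}\int_{B_r(x)}e(t,y)\,dy\,dt .\]

\begin{prop}\label{morrey}
There exist $\beta\in(0,\frac14)$ and $C$, depending only on $a>\frac14$, with the following property. If $w,f,g$ are smooth, $\dv w=0$ and
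\begin{equation}\label{weq}
\cL w+\Pi\cN(w)=\Pi(f+\dv g)\quad\mbox{on }[\tau_1,\tau_2],
\end{equation}
then
\[\langle|w|^4\rangle\leq C\Big(\lambda+\big\langle|f|^{4/3}+|g|^2\big\rangle+e^{-\lambda(\tau_2-\tau_1)}\|w(\tau_1)\|_{L^\infty}^2\Big).\]
\end{prop}

The rest of this section is pathwise. Fix $N$, and let $v$ solve $\cL v=\Pi F[v]$ with a smooth divergence free initial condition $v_0$. Set $\cF=1_{\{t>0\}}F[v]$ and
\[\phi_k=v-G_{>k}*\cF,\qquad R_k=\cF-F_k[\phi_k].\]
The remainder $R_k$ is used only for $t\geq t_k/2$. By \eqref{GJ},
\begin{equation}\label{phik}
\cL\phi_k=\Pi J_k*\cF,\qquad\phi_k(0)=v_0,\qquad\phi_{k/2}=\phi_k-G_k*\cF .
\end{equation}
We argue by downward induction on the scale, with the hypothesis
\[(\cH_k)\qquad[\phi_k]_k\leq k^{-\epsilon},\qquad[R_k]^*_k\leq k^{-A}.\]
In the lemmas below, all times belong to an interval $I$ and all scales are at least $K_I$. Where $(\cH_k)$ holds, \eqref{tree} gives
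\begin{equation}\label{Fbound}
[\cF]_k^*\lesssim(\mu_k+[\phi_k]_k)^2\lesssim k^{-\epsilon}(\mu_k+[\phi_k]_k).
\end{equation}

\subsection{Passing to the next scale}

\begin{lemma}\label{improve}
Let $M=k\mu_k$ and $\Phi=k[\phi_k]_k$. Let $\tau_1\geq2t_k$ and $\tau_2\geq\tau_1+t_k$. Suppose that $(\cH_k)$ holds on $[\tau_1-t_k,\tau_2]$ and that
\begin{equation}\label{start}
\Phi^4\leq e^{M^2(\tau_2-\tau_1)}M^4\quad\mbox{on }[\tau_1-t_k,\tau_1].
\end{equation}
Then $[\phi_k]_k\lesssim k^{-2\epsilon}\log k$ at time $\tau_2$.
\end{lemma}
\begin{proof}
Write $\phi=\phi_k$.

\noindent{\bf Step 1: A deterministic equation.}
Let $F^0=\sum_mF_k^{m,0}(\phi,\dots,\phi)$ be the part of the effective force which contains no noise. Write
\[E:=\cF-F^0=E'+\dv S',\qquad S'=S^{1,1}(\phi)+S^{0,2}.\]
Apart from $R_k$, all terms of $E'$ have $n\geq1$ and $m+n\geq3$. So \eqref{tree} and $(\cH_k)$ give
\begin{equation}\label{ES}
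k^3[E']_k^*\lesssim M(M+\Phi)^2,\qquad k^3[S']_k^*\lesssim M(M+\Phi),\qquad[E]_k^*\lesssim k^{-\epsilon}\mu_k .
\end{equation}
These norms do not control $E$ pointwise in time, so we remove its rough part. With $*_t$ the convolution in time, set
\[y=\chi(k^2\cdot)*_tJ_k*E,\qquad w^0=\phi+G_{>k}*F^0,\qquad w=w^0-\Pi y .\]
The kernel $\chi*_tJ_1$ is regular. Moreover $\cL y=J_k*E+k^2\cK_k*E$ with the regular kernel $\cK=\chi'*_tJ_1-\chi*_t\Delta J_1$. Lemma \ref{local} (ii), and the integrability of $G_{>1}$ and $\nabla G_{>1}$, give
\begin{equation}\label{wphi}
|\Pi y|\leq M,\qquad|w^0-\phi|\lesssim k[\phi]_k^2\leq k^{-\epsilon}\Phi .
\end{equation}
By \eqref{GJ} and \eqref{phik}, we have $\cL w^0=\Pi(F^0+J_k*E)$. Hence
\[\cL w+\Pi\cN(w)=\Pi\Big(\big[F^0+\cN(w^0)\big]+\big[\cN(w)-\cN(w^0)\big]-k^2\cK_k*E\Big).\]
In the first bracket, the terms of weight at most $\bar n$ cancel. The others contain at least $\bar n+2$ factors $\phi$. Since $\epsilon\bar n\geq3$, their sum is a bounded function plus the divergence of a bounded function, with bounds $O(1)$. The second bracket is estimated by \eqref{wphi}, and the last term by \eqref{ES} and Lemma \ref{local} (ii). Thus $w$ solves \eqref{weq} with
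\begin{equation}\label{fg}
|f|\preceq M(M+\Phi)^2,\qquad|g|\preceq M(M+\Phi).
\end{equation}

\noindent{\bf Step 2: The Morrey bound.}
Take $\lambda=M^2\leq k^2$ and $r_0=1/k$, so that $\langle M^4\rangle\lesssim M^2$. The quantity $\langle\cdot\rangle$ is invariant under space translations, and $\lambda t_k\leq\Lambda$. So $e\preceq e'$ implies
\[\langle e\rangle\lesssim\langle e'\rangle+k^{-2}e^{-\lambda(\tau_2-\tau_1)}\sup_{[\tau_1-t_k/2,\tau_1]}e' .\]
For $e'=\Phi^4$ or $e'=|w|^4$, the last term is $O(M^2)$ by \eqref{start} and \eqref{wphi}. The initial term in Proposition \ref{morrey} is $O(M^2)$ for the same reason. That proposition, \eqref{fg}, and the inequalities of Jensen and Young give, for every $\varsigma>0$,
\[\langle|w|^4\rangle\leq\varsigma\langle\Phi^4\rangle+C(\varsigma)M^2 .\]
On the other hand, \eqref{reg}, \eqref{Fbound} and \eqref{wphi} give $\Phi\preceq|w|+M+k^{-\epsilon}\log k\,\Phi$. Taking $\varsigma$ small and $k_0$ large, we obtain $\langle\Phi^4\rangle\lesssim M^2$.

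Now take $r=1/k$ in the definition of $\langle\cdot\rangle$. On $[\tau_2-t_k/2,\tau_2]$ we get
\[\mathrm{Av}_k|\phi|\lesssim\big(k^5k^{-2-\beta}M^2\big)^{1/4}=k^{1-(\beta-2\epsilon)/4}=k^{1-2\epsilon}.\]
Since $[\cF]_k^*\lesssim k^{-2\epsilon}$, a second use of \eqref{reg} concludes the proof.
\end{proof}

\begin{lemma}\label{pass}
Let $s\geq4t_k$. Suppose that $(\cH_k)$ holds on $[s-t_k,t]$ and that $[\phi_k]_k\lesssim k^{-2\epsilon}\log k$ there. Then $(\cH_{k/2})$ holds on $[s,t]$.
\end{lemma}
\begin{proof}
By \eqref{phik} and Lemma \ref{local},
\begin{equation}\label{down}
[\phi_{k/2}]_{k/2}\preceq[\phi_k]_k+[\cF]_k^*,
\end{equation}
which gives the first bound in $(\cH_{k/2})$. For the second one, set $\psi=\phi_k-G_k*F_k[\phi_k]$. Then
\begin{equation}\label{Rrec}
R_{k/2}=R_k+\big(F_k[\phi_k]-F_{k/2}[\psi]\big)+\big(F_{k/2}[\psi]-F_{k/2}[\psi-G_k*R_k]\big).
\end{equation}
The formal series $\mathbb F=F[\phi_k+G_{>k}*\mathbb F]$ also satisfies
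\[\mathbb F=F\big[(\phi_k-G_k*\mathbb F)+G_{>k/2}*\mathbb F\big].\]
By uniqueness of formal solutions, the terms of weight at most $\bar n$ cancel in the first bracket of \eqref{Rrec}. The remaining terms are compositions of the maps $F_{k/2}^{m,n}$ and $G_k*F_k^{m',n'}$. By \eqref{tree} and Lemma \ref{local}, each has norm $O(k^{-\epsilon(\bar n+2)})$. Each term of the second bracket contains a factor $G_k*R_k$ and at least one other factor of size $O(k^{-\epsilon})$. Hence
\[[R_{k/2}]^*_{k/2}\leq C_0k^{-A}+Ck^{-A-\epsilon}\leq(k/2)^{-A}.\qedhere\]
\end{proof}

\subsection{The initial layer}
Let $I_j=[t_j,4t_j]$, and let $\|\cdot\|_0$ denote the norm of $\cC^{-1/2-\kappa_0}$. The next lemma is linear, and will also be applied to differences of solutions.

\begin{lemma}\label{layer}
Let $\cL\phi=\Pi J_k*\cF$ and $\phi(0)=v_0$, where $\cF$ is smooth and vanishes for $t<0$. Suppose that for every $j\geq2k$ we have $\cF=E_j+\dv S_j$ on $I_j$, with
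\begin{equation}\label{layerhyp}
[E_j]_j^*\leq b\mu_j^3,\qquad j[S_j]_j^*\leq b\mu_j^2 .
\end{equation}
Then, on $[2t_k,16t_k]$,
\[[\phi]_k\lesssim k^{-\epsilon/2}\mu_k\|v_0\|_0+\log k\Big(b\mu_k^2+\sup_{[t_k,16t_k]}[\cF]_k^*\Big).\]
\end{lemma}
\begin{proof}
For $t\in[t_k,16t_k]$, Duhamel's formula gives $\phi(t)=e^{t\Delta}v_0+\Pi\cK_k*\cF(t)$ with $\cK$ regular. The first term is $O(k^{1/2+\kappa_0}\|v_0\|_0)$ in $L^\infty$. As in Lemma \ref{local}, the projection $\Pi$ costs a factor $\log k$.

Split $(0,t]$ into $[t_k,t]$ and the intervals $I_j$, $j\geq2k$. The first piece contributes $O(k\sup[\cF]_k^*)$. On $I_j$, use a partition of unity at the space scale $1/j$, and move the divergence onto the kernel. This piece contributes at most
\begin{equation}\label{layerj}
Cb\,(j\mu_j^3+k\mu_j^2)=Cb\,(j^{-1/2+3\epsilon}+kj^{-1+2\epsilon}).
\end{equation}
The sum over $j\geq2k$ is $O(bk\mu_k^2)$. This bounds $\|\phi(t)\|_{L^\infty}$, and \eqref{reg} concludes the proof.
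\end{proof}

\subsection{Bounds uniform in the cutoff}

\begin{prop}\label{apriori}
(i) Let $T\geq1$ and $K\geq\max(K_{[0,T]},\|v_0\|_0^{4/\epsilon})$. For every $k\geq K$, $(\cH_k)$ holds on $[t_k,T]$, and $[\phi_k]_k\leq\mu_k$ on $I_k$. Moreover $\|v(t)\|_{\cC^{-1/2}}\lesssim K$ for $t\in[2t_K,T]$.

(ii) For all $t>0$ and all $v_0$, we have $\|v(t)\|_{\cC^{-1/2}}\lesssim K_{[t-1,t]}+t^{-2}$.
\end{prop}
\begin{proof}
{\bf Step 1: Very small scales.}
Here the constants may depend on $N$, $v_0$ and the sample. Since $\cF$ is smooth, \eqref{reg} gives $[\phi_k]_k=O(1/k)$. Substitute the identity $\cF=F[\phi_k+G_{>k}*\cF]$ into itself $\bar n$ times. This writes $R_k$ as a finite sum of trees with smooth leaves and at least $\bar n/4-1$ edges. Each edge has norm $O(k^{-2})$ on every space $L_t^\infty C_x^i$, so $R_k=O(k^{2-\bar n/2})$. Thus, for all $k$ large enough, $(\cH_k)$ holds and $[\phi_k]_k\leq\mu_k$ on $[t_k,T]$.

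\noindent{\bf Step 2: The induction for (i).}
Suppose that the first two assertions of (i) hold at all scales $j\geq k$, where $k/2\geq K$. Then \eqref{layerhyp} holds with $b=C$, if $\dv S_j$ is the part of $F_j[\phi_j]$ of weight one. Let $Y=\sup_{[t_k,16t_k]}[\phi_k]_k$. Lemma \ref{layer} and \eqref{Fbound} give, on $[2t_k,16t_k]$,
\[[\phi_k]_k\lesssim k^{-\epsilon/4}\mu_k+k^{-\epsilon}\log k\,(\mu_k+Y).\]
Since $[\phi_k]_k\leq\mu_k$ on $I_k$, it follows that $Y\leq\mu_k$. Hence $[\phi_k]_k\lesssim k^{-\epsilon/4}\mu_k$ on $[2t_k,16t_k]$. By \eqref{down}, we get $[\phi_{k/2}]_{k/2}\leq\mu_{k/2}$ on $I_{k/2}$.

Next, \eqref{start} holds with $\tau_1=2t_k$, so Lemma \ref{improve} applies for every $\tau_2\in[3t_k,T]$. Lemma \ref{pass} then gives $(\cH_{k/2})$ on $[t_{k/2},T]$.

\noindent{\bf Step 3: The induction for (ii).}
Let $s_k=\max(t-1,0)+10k^{-1/2}$. Suppose that $(\cH_k)$ holds on $[s_k,t]$. Apply Lemma \ref{improve} with $\tau_1=\tau_2-k^{-1/2}$. Condition \eqref{start} is now automatic, because $\Phi\leq k$ and $M^2k^{-1/2}\geq k^{1/2}$. Since $s_{k/2}-s_k\geq k^{-1/2}+2t_k$, Lemma \ref{pass} gives $(\cH_{k/2})$ on $[s_{k/2},t]$. Hence $(\cH_k)$ holds on $[t-t_k,t]$ for all $k\geq K$, for some scale $K\lesssim K_{[t-1,t]}+t^{-2}$.

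\noindent{\bf Step 4: The bound on $v$.}
In both cases, $(\cH_k)$ holds on $[t-t_k,t]$ for all $k\geq K$. Let $y_k$ be the supremum of $[\phi_k]_k$ on this interval. By \eqref{phik}, Lemma \ref{local} and \eqref{Fbound} at the scale $k/2$,
\[y_k\leq\tfrac12y_{k/2}+C(\mu_k+y_{k/2})^2\leq\tfrac35y_{k/2}+C\mu_k^2 .\]
Hence $y_k\lesssim(K/k)^{1/2}$ and $[\cF]_k^*\lesssim Kk^{-1+2\epsilon}$. We conclude by Lemma \ref{local} (ii) and the identity
\begin{equation}\label{sum}
v=\phi_K+\sum_{k>K}G_k*\cF.\qedhere
\end{equation}
\end{proof}

\section{Strong convergence of the renormalized approximations}\label{s6}

\begin{prop}\label{stab}
Let $v$ and $v'$ be solutions with cutoffs $N\leq N'$ and smooth initial conditions $v_0$ and $v_0'$. Let $K$ satisfy the assumption of Proposition \ref{apriori} (i) for both. Then
\[\sup_{t\in[2t_K,T]}\|v(t)-v'(t)\|_{\cC^{-1}}\lesssim Ke^{K^2T}d,\qquad d:=N^{-\delta}+\|v_0-v_0'\|_0 .\]
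\end{prop}
\begin{proof}
A hat denotes the difference between the quantities attached to $v$ and to $v'$. Set
\[\|e\|_{(k)}=\sup_{[t_k,T]\times\TT^3}e^{-K^2t}e(t,x),\qquad D=\sup_{k\geq K}\mu_k^{-1}\big\|[\hat\phi_k]_k\big\|_{(k)}.\]
By Step 1 of the previous proof, $D$ is finite. All our estimates look backwards in time and the weight is decreasing, so the weight does not change their constants.

\noindent{\bf Step 1: The forces.}
Let $r_k=\|[\hat R_k]_k^*\|_{(k)}$. Take the difference in \eqref{Rrec}, one factor at a time, and use \eqref{tree} and \eqref{treediff}. This gives
\[r_{k/2}\leq(C_0+Ck^{-\epsilon})r_k+Ck^{-A}(d+D).\]
Since $r_k\leq2k^{-A}$ and $d>0$, the bound $r_k\leq k^{1-A}(d+D)$ holds for all large $k$. As $2^{A-1}\geq2C_0$, it propagates to all $k\geq K$. Taking the difference in $\cF=F_k[\phi_k]+R_k$, we deduce
\begin{equation}\label{hatF}
\big\|[\hat\cF]_k^*\big\|_{(k)}\lesssim k^{-\epsilon}\mu_k(d+D).
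\end{equation}
On $I_j$, both solutions satisfy $[\phi_j]_j\leq\mu_j$, and $K^2t\leq4\Lambda$. So $\hat\cF$ satisfies \eqref{layerhyp} for all $j\geq K$, with $b=C(d+D)$.

\noindent{\bf Step 2: The fields.}
Set $d'=d+K^{-\epsilon}\log K\,(d+D)$. We estimate $[\hat\phi_k]_k$ in three regions.

On $I_k$, Lemma \ref{layer} at the scale $2k$, followed by \eqref{down}, gives $[\hat\phi_k]_k\lesssim\mu_kd'$.

For $k>K$ and $t\geq4t_k$, use $\hat\phi_k=\hat\phi_{k/2}+G_k*\hat\cF$ and $\frac12\mu_{k/2}\leq2^{-1/2}\mu_k$. With \eqref{hatF}, this gives
\[e^{-K^2t}[\hat\phi_k]_k\leq\mu_k\big(2^{-1/2}D+Cd'\big).\]

For $k=K$, let $y=\sup_{[2t_K,T]}e^{-K^2t}\|\hat\phi_K(t)\|_{L^\infty}$. For $t\geq4t_K$ use \eqref{theta}, where $\Theta_K$ looks back by at least $K^{-2}/2$. For earlier times use the bound on $I_K$. We obtain $y\leq e^{-1/2}y+CK\mu_Kd'$. By \eqref{reg}, it follows that $e^{-K^2t}[\hat\phi_K]_K\lesssim\mu_Kd'$ for $t\geq4t_K$.

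Altogether $D\leq2^{-1/2}D+Cd'$, so that $D\lesssim d$ if $k_0$ is large. The conclusion follows from \eqref{sum}, \eqref{hatF} and Lemma \ref{local} (ii).
\end{proof}

\noindent{\it Proof of Theorem \ref{main}.}
(i) We may assume $T\geq1$. The field $v_N=u_N-X_N$ starts from $P_N(u_0-X(0))$. With $Z=1+\|u_0\|_\cE+\|X(0)\|_\cE$, we have for $N\leq N'$
\[\|v_N(0)\|_0\lesssim Z,\qquad\|v_N(0)-v_{N'}(0)\|_0\lesssim ZN^{-(\kappa_0-\kappa)}.\]
Hence we can choose $K$ independent of $N$, with moments of all orders, such that $2t_K\leq\tau$ and Proposition \ref{apriori} (i) applies for every $N$. Interpolate between the bound in $\cC^{-1/2}$ and Proposition \ref{stab}. With $\delta_1=\min(\delta,\kappa_0-\kappa)$, this gives
\begin{equation}\label{cauchy}
\sup_{[\tau,T]}\|v_N-v_{N'}\|_\cE\lesssim K\min\big(1,\,Ze^{K^2T}N^{-\delta_1}\big)^{2\kappa}.
\end{equation}
Moreover $\sup_{[0,T]}\|X_N-X\|_\cE\lesssim N^{-\kappa/2}\sup_{[0,T]}\|X\|_{\cC^{-1/2-\kappa/2}}$. So $u_N$ converges to an adapted process $u$, and \eqref{as} holds.

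On the event $\{2K^2T\leq\delta_1\log N\}$, the right hand side of \eqref{cauchy} is at most $KZN^{-\kappa\delta_1}$. The complement of this event has probability $O((\log N)^{-q})$ for every $q$. The Cauchy-Schwarz inequality gives \eqref{strong}.

Let $\psi$ be a fixed test function and $t\leq t_K$. The computation leading to \eqref{layerj} gives
\[\big|\big(v_N(t)-e^{t\Delta}v_N(0),\psi\big)\big|\leq C(\psi)\sum_{j:\,t_j\leq t}\big(j\mu_j^3+\mu_j^2\big).\]
This tends to $0$ as $t\to0$, uniformly in $N$. Hence $u(t)\to u_0$ in distributions.

(ii) Propositions \ref{apriori} and \ref{stab} hold for all initial conditions simultaneously, outside one null set. Apply them to two sequences of initial conditions, or to two cutoff functions, and interpolate as above. This gives all the claims of (ii).

(iii) This follows from Proposition \ref{apriori} (ii), since the moments of $K_{[t-1,t]}$ and of $\|X(t)\|_\cE$ are bounded uniformly in $t$.

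(iv) Write $u(t;u_0,W)$ for the solution. It is continuous in $u_0$ and, like $u_N$, it depends only on the increments of $W$ on $[0,t]$. The smooth solutions of \eqref{uN} have the flow property, and $u_N(s)\to u(s)$ in $\cE$. By (ii), we can pass to the limit and obtain a.s.
\[u(t+s;u_0,W)=u\big(t;u(s;u_0,W),W(s+\cdot)-W(s)\big).\]
This gives the Markov property, and the continuity in $u_0$ gives the Feller property. The proof of (iii) also bounds $u(t)$ in $\cC^{-1/2-\kappa/2}$, which is compactly embedded in $\cE$. The Krylov-Bogoliubov theorem provides an invariant measure, and its moments are finite by \eqref{cdi}. \hfill$\Box$

\section{Appendix}\label{s7}

This section contains the proof of Proposition \ref{morrey}. Set $\tilde f=f+\lambda w$, so that
\[(\cL+\lambda)w+\Pi\cN(w)=\Pi(\tilde f+\dv g),\]
and let
\[\cP=\big\langle|\tilde f|^{4/3}+|g|^2\big\rangle+e^{-\lambda(\tau_2-\tau_1)}\|w(\tau_1)\|_{L^\infty}^2 .\]
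By translation invariance it suffices to consider balls centred at $0$. Define
\[\cD_w(r)=\int_{\tau_1}^{\tau_2}e^{-\lambda(\tau_2-t)}\int_{B_r}\big(|\curl w|^2+|w|^4\big)\,dx\,dt .\]

\subsection{Comparison with a locally unforced solution}
Fix $r\in[r_0,1]$ and let $\chi_r=\chi(|x|/r)$. The field $\psi(x)=\int_0^1s\,w(\tau_1,sx)\times x\,ds$ satisfies $\curl\psi=w(\tau_1)$ and $|\psi(x)|\leq|x|\,\|w(\tau_1)\|_{L^\infty}$. Let $\bar w$ be the smooth solution on the whole torus of
\begin{align*}
(\cL+\lambda)\bar w+\Pi\cN(\bar w)&=\Pi\big((1-\chi_r)\tilde f+\dv((1-\chi_r)g)\big),\\
\bar w(\tau_1)&=w(\tau_1)-\curl(\chi_r\psi).
\end{align*}
Its force and its initial condition vanish in $B_{r/2}$.

Let $d=w-\bar w$ and $h=(w+\bar w)/2$. Then
\[\big(|w|^2w-|\bar w|^2\bar w\big)\cdot d\geq|h|^2|d|^2+\tfrac14|d|^4,\]
and
\[\Big|\int\dv(w\otimes w-\bar w\otimes\bar w)\cdot d\Big|=\Big|\int\big((d\cdot\nabla)d\big)\cdot h\Big|\leq a\int|h|^2|d|^2+\frac1{4a}\int|\nabla d|^2 .\]
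Since $4a>1$, testing the equation for $d$ with $d$ gives, for some $c>0$,
\[\Big(\frac12\frac d{dt}+\lambda\Big)\|d\|_{L^2}^2+c\int\big(|\nabla d|^2+|d|^4\big)\leq C\int_{B_r}\big(|\tilde f|^{4/3}+|g|^2\big).\]
Moreover $\|d(\tau_1)\|_{L^2}^2\lesssim r^3\|w(\tau_1)\|_{L^\infty}^2$. Multiplying by $e^{-\lambda(\tau_2-t)}$ and integrating, we obtain
\begin{equation}\label{comp}
\cD_{w-\bar w}(r)\lesssim r^{2+\beta}\cP .
\end{equation}
The same computation with $\bar w=0$, and with the force on the whole torus, gives
\begin{equation}\label{glob}
\cD_w(1)\lesssim\cP .
\end{equation}

\subsection{A weighted vorticity estimate}
Let $\omega=\curl\bar w$ and $e=|\omega|^2+|\bar w|^4$. Take $\zeta=|x|^{-\beta}\chi(2|x|/r)$ with $\beta<\frac14$. The field
\[\curl(\zeta^2\omega)=-\zeta^2\Delta\bar w+2\zeta\nabla\zeta\times\omega\]
is square integrable, divergence free and supported in $B_{r/2}$. When we test the equation for $\bar w$ with it, the pressure and the force disappear. Integrate by parts in the cubic term, and use $\nabla(|\bar w|^2\bar w):\nabla\bar w\geq|\bar w|^2|\nabla\bar w|^2$. This yields
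\begin{multline*}
\Big(\frac12\frac d{dt}+\lambda\Big)\int\zeta^2|\omega|^2+\int\zeta^2\Big(|\Delta\bar w|^2-|\bar w||\nabla\bar w||\Delta\bar w|+a|\bar w|^2|\nabla\bar w|^2\Big)\\
\leq C\int\zeta|\nabla\zeta|\Big(|\omega||\Delta\bar w|+|\bar w||\nabla\bar w||\omega|+|\bar w|^3|\nabla\bar w|\Big).
\end{multline*}
The quadratic form on the left is positive definite because $4a>1$. By Young's inequality,
\[\Big(\frac12\frac d{dt}+\lambda\Big)\int\zeta^2|\omega|^2+c\int\zeta^2\big(|\Delta\bar w|^2+|\bar w|^2|\nabla\bar w|^2\big)\leq C\int|\nabla\zeta|^2e .\]

Now apply Hardy's inequality $\int|x|^{-2}|\varphi|^2\leq4\int|\nabla\varphi|^2$ in $\RR^3$ to $\varphi=\zeta|\bar w|^2$ and to $\varphi=\zeta\omega$. For the latter, use $\int|\nabla\varphi|^2=\int|\curl\varphi|^2+|\dv\varphi|^2$, together with $\dv\omega=0$ and $\curl\omega=-\Delta\bar w$. We get
\[\Big(\frac12\frac d{dt}+\lambda\Big)\int\zeta^2|\omega|^2+c'\int\frac{\zeta^2}{|x|^2}\,e\leq C'\int|\nabla\zeta|^2e,\]
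where $c'>0$ and $C'$ depend only on $a$, and not on $\beta$. Since
\[|\nabla\zeta|^2\leq2\beta^2\frac{\zeta^2}{|x|^2}+Cr^{-2-2\beta}1_{B_r},\]
we fix $\beta\in(0,\frac14)$ such that $4\beta^2C'\leq c'$, and absorb the first term. Recall that $\zeta\omega=0$ at time $\tau_1$. Integrating against $e^{-\lambda(\tau_2-t)}$, we obtain
\begin{equation}\label{decay}
\cD_{\bar w}(s)\lesssim(s/r)^{2+2\beta}\cD_{\bar w}(r),\qquad s\leq r/4 .
\end{equation}

\subsection{Proof of the Morrey estimate}
By \eqref{comp} and \eqref{decay}, for $r\in[r_0,1]$ and $\vartheta\leq\frac14$,
\[\cD_w(\vartheta r)\leq C\vartheta^{2+2\beta}\cD_w(r)+Cr^{2+\beta}\cP .\]
Fix $\vartheta$ such that $C\vartheta^\beta\leq\frac12$. Then
\[(\vartheta r)^{-2-\beta}\cD_w(\vartheta r)\leq\tfrac12r^{-2-\beta}\cD_w(r)+C\cP .\]
Iterating from \eqref{glob}, we deduce $\langle|w|^4\rangle\lesssim\cP$. Finally, $|\lambda w|^{4/3}\leq\varsigma|w|^4+C(\varsigma)\lambda^2$ for every $\varsigma>0$, and $\langle\lambda^2\rangle\lesssim\lambda$. Taking $\varsigma$ small, we absorb the contribution of $\lambda w$ to $\cP$. This proves Proposition \ref{morrey}. \hfill$\Box$

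\begin{thebibliography}{99}
\bibitem{AB} Avram, F. \& Brown, L., A generalized H\"older inequality and a generalized Szeg\H o theorem, {\it Proc. Amer. Math. Soc.} {\bf 107} (1989).

\bibitem{BM18} Bessaih, H. \& Millet, A., On stochastic modified 3D Navier-Stokes equations with anisotropic viscosity, {\it J. Math. Anal. Appl.} {\bf 462} (2018), 915--956.

\bibitem{BM22} Bessaih, H. \& Millet, A., Strong $L^2$ convergence of time Euler schemes for stochastic 3D Brinkman-Forchheimer-Navier-Stokes equations, {\it Stoch. PDE: Anal. Comp.} {\bf 10} (2022).

\bibitem{CG} Chevyrev, I. \& Gubinelli, M., Large field problem in coercive singular PDEs, arXiv:2510.20716.

\bibitem{DPD} Da Prato, G. \& Debussche, A., Two-dimensional Navier-Stokes equations driven by a space-time white noise, {\it J. Funct. Anal.} {\bf 196} (2002), 180--210.

\bibitem{Duch} Duch, P., Flow equation approach to singular stochastic PDEs, arXiv:2109.11380.

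\bibitem{DGR} Duch, P., Gubinelli, M. \& Rinaldi, P., Parabolic stochastic quantisation of the fractional $\Phi^4_3$ model in the full subcritical regime, arXiv:2303.18112.

\bibitem{Edm} Edmonds, J., Matroids and the greedy algorithm, {\it Math. Programming} {\bf 1} (1971), 127--136.

\bibitem{Gia} Giaquinta, M., Multiple Integrals in the Calculus of Variations and Nonlinear Elliptic Systems, Princeton University Press, 1983.

\bibitem{GH} Gubinelli, M. \& Hofmanov\'a, M., Global solutions to elliptic and parabolic $\Phi^4$ models in Euclidean space, {\it Comm. Math. Phys.} {\bf 368} (2019).

\bibitem{GIP} Gubinelli, M., Imkeller, P. \& Perkowski, N., Paracontrolled distributions and singular PDEs, {\it Forum Math. Pi} {\bf 3} (2015).

\bibitem{Hai} Hairer, M., A theory of regularity structures, {\it Invent. Math.} {\bf 198} (2014), 269--504.

\bibitem{HaRo} Hairer, M. \& Rosati, T., Global existence for perturbations of the 2D stochastic Navier-Stokes equations with space-time white noise, {\it Ann. PDE} {\bf 10} (2024).

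\bibitem{HR} Hajduk, K.W. \& Robinson, J.C., Energy equality for the 3D critical convective Brinkman-Forchheimer equations, {\it J. Differential Equations} {\bf 263} (2017), 7141--7161.

\bibitem{HZZ} Hofmanov\'a, M., Zhu, R. \& Zhu, X., Global existence and non-uniqueness for 3D Navier-Stokes equations with space-time white noise, arXiv:2112.14093.

\bibitem{KCM} Kinra, K., Cipriano, F. \& Mohan, M.T., Martingale solution, invariant measure and ergodicity for stochastic convective Brinkman-Forchheimer equations on general domains in $\RR^d$, arXiv:2109.05510.

\bibitem{KM} Kinra, K. \& Mohan, M.T., Stochastic convective Brinkman-Forchheimer equations on general unbounded domains, arXiv:2007.09376.

\bibitem{Kup} Kupiainen, A., Renormalization group and stochastic PDEs, {\it Ann. Henri Poincar\'e} {\bf 17} (2016), 497--535.

\bibitem{MoW} Moinat, A. \& Weber, H., Space-time localisation for the dynamic $\Phi^4_3$ model, {\it Comm. Pure Appl. Math.} {\bf 73} (2020).

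\bibitem{MW} Mourrat, J.-C. \& Weber, H., The dynamic $\Phi^4_3$ model comes down from infinity, {\it Comm. Math. Phys.} {\bf 356} (2017), 673--753.

\bibitem{Yam} Yamazaki, K., Remarks on the three-dimensional Navier-Stokes equations with Lions' exponent forced by space-time white noise, arXiv:2508.16906.

\bibitem{ZZ} Zhu, R. \& Zhu, X., Three-dimensional Navier-Stokes equations driven by space-time white noise, {\it J. Differential Equations} {\bf 259} (2015), 4443--4508.
\end{thebibliography}
\end{document}
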